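\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algorithmic}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{fact}{Fact}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{model}{Model}
\newtheorem{assumption}{Assumption}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Sym}{\mathbb{S}}
\newcommand{\eps}{\epsilon}
\newcommand{\lam}{\lambda}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\normop}[1]{\lVert#1\rVert_{\mathrm{op}}}
\newcommand{\normf}[1]{\lVert#1\rVert_{\mathrm{F}}}
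\newcommand{\ip}[2]{\langle#1,#2\rangle}
\newcommand{\id}{\mathbf{I}}
\newcommand{\mb}{\mathbf{B}}
\newcommand{\mg}{\mathbf{G}}
\newcommand{\mh}{\mathbf{H}}
\newcommand{\mq}{\mathbf{Q}}
\newcommand{\ms}{\mathbf{S}}
\newcommand{\mt}{\mathbf{T}}
\newcommand{\mU}{\mathbf{U}}
\newcommand{\my}{\mathbf{Y}}
\newcommand{\mz}{\mathbf{Z}}
\newcommand{\msig}{\boldsymbol{\Sigma}}
\newcommand{\mrho}{\boldsymbol{\rho}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\Nor}{\mathsf{N}}
\newcommand{\st}{\theta^\star}
\newcommand{\Est}{\mathsf{Estimate}}
\newcommand{\FF}{\mathsf{FourthFilter}}
\newcommand{\Whiten}{\mathsf{Whiten}}
\newcommand{\Reg}{\mathsf{Regress}}

\title{Robust Regression Without Sum-of-Squares:\\ Optimal Rates for Subgaussian Designs in Least-Squares Time}
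\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study linear regression when an $\eps$-fraction of the samples is adversarially corrupted and the covariance of the design is unknown. Fast algorithms for this problem incur error $\sigma\sqrt{\kappa\eps}$ and require $\eps\kappa\lesssim1$, where $\sigma$ is the noise level and $\kappa$ is the condition number. The optimal error is $\sigma\eps^{3/4}$, for every $\kappa$. For general subgaussian designs it was previously attained only by sum-of-squares semidefinite programs.

We attain the optimal error for every subgaussian design, with $\tO(d^2/\eps+d/\eps^{3/2})$ samples and in time $\tO(nd^{\omega-1})$. Up to logarithms, this is the time needed to form the normal equations of ordinary least squares. The algorithm also covers log-concave designs and product designs with bounded kurtosis. It yields robust mean and covariance estimators for the same classes, with errors $O(\eps^{3/4})$ and $O(\sqrt\eps)$ in affine-invariant norms.

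There are two ingredients. First, the fourth moments of any subgaussian vector satisfy a simple operator inequality, which is tested by a single $d\times d$ density matrix. Second, a potential function built from resolvents enforces the resulting fourth moment bound using polylogarithmically many linear system solves, and loses no dimension-dependent factor in the error.
\end{abstract}

\section{Introduction}

In linear regression we observe pairs $(X,y)\in\R^d\times\R$ with $y=\ip{\st}{X}+\nu$, where $\nu$ is independent noise of scale $\sigma$. We wish to estimate $\st$ in the norm induced by $\msig:=\E[XX^\top]$. In the \emph{strong contamination model}, an adversary inspects the sample and replaces an $\eps$-fraction of it, covariates included. Under fourth moment assumptions the best possible error is $\Theta(\sigma\eps^{3/4})$, regardless of the dimension and of the condition number $\kappa$ of $\msig$ \cite{BP21}.

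Efficient algorithms come in two kinds. Sum-of-squares (SoS) algorithms \cite{KKM18,BP21} achieve the optimal error when the fourth moments of the design have an SoS certificate, and every subgaussian design has one \cite{DHPT25}. They solve semidefinite programs over moment matrices indexed by the samples, so their running time is a large polynomial. Algorithms based on filtering and gradient descent \cite{PSBR20,DKK+19,CAT+20,JLST21,ABCS26} are fast, but they only inspect second moments. Jambulapati, Li, Schramm and Tian \cite{JLST21} brought the error of this second family down to $O(\sigma\sqrt{\kappa\eps})$ for $\eps\kappa\lesssim1$, using $\tO(d^2/\eps^3+d/\eps^4)$ samples. They singled out $\sqrt\eps$ as a barrier for fast methods. This leaves the following question.
\begin{quote}
Can the statistical guarantee of sum-of-squares be had at the cost of ordinary least squares?
\end{quote}
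We show that it can, for all subgaussian designs and for several other standard classes.

\subsection{Our results}

Throughout, $\omega\in[2,3]$ is any exponent for which two $d\times d$ matrices can be multiplied in time $O(d^\omega)$. Forming the Gram matrix of $n\ge d$ points by block multiplication takes time $O(nd^{\omega-1})$. We call a design \emph{subgaussian} if $\msig^{-1/2}X$ is $O(1)$-subgaussian.

\begin{theorem}[informal, see Theorem~\ref{thm:main}]\label{thm:infmain}
Let the design be subgaussian with unknown second moment matrix $\msig$. Let the noise have mean zero and fourth moment $O(\sigma^4)$, and let $\eps$ be at most a small constant. Given $n=O(d^2\log(2d)/\eps+d/\eps^{3/2})$ $\eps$-corrupted samples, there is an algorithm that runs in time $\tO(nd^{\omega-1})$ and, with probability $\frac9{10}$, returns $\hat\theta$ with
\[\norm{\hat\theta-\st}_{\msig}=O(\sigma\eps^{3/4}).\]
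The condition number enters only through logarithmic factors in the running time.
\end{theorem}

The error is optimal. Take $d=1$ and $X\equiv1$. The adversary can turn labels equal to $\sigma\eps^{-1/4}$ with probability $\eps/2$, and to zero otherwise, into labels that are identically zero. Both label distributions are admissible, and their means differ by $\sigma\eps^{3/4}/2$. The quadratic sample size is likely necessary as well. Statistical query lower bounds indicate that, even for Gaussian designs, efficient algorithms need about $d^2$ samples to improve on $\sigma\sqrt{\kappa\eps}$ \cite{DKS19,ABCS26}.

Regression is a consequence of a general routine for removing outliers, which also applies to unlabeled data.

\begin{theorem}[informal, see Corollary~\ref{cor:mean}]\label{thm:infmean}
With the same sample size and running time, the mean of any subgaussian distribution with unknown covariance can be robustly estimated to Mahalanobis error $O(\eps^{3/4})$, and its covariance to relative spectral error $O(\sqrt\eps)$.
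\end{theorem}

To our knowledge, these are the first algorithms without SoS that beat error $\sqrt\eps$, for regression or for mean estimation, on general subgaussian distributions with unknown covariance.

Both theorems hold for a larger class of distributions, which we call \emph{tame} (Definition~\ref{def:tame}). It contains the affine images of product distributions with bounded kurtosis, of distributions satisfying a Poincar\'e inequality, and of log-concave distributions. That it also contains all subgaussian distributions is our main structural result, Theorem~\ref{thm:subg}.

\paragraph{What we do not achieve.} The algorithms of \cite{JLST21} apply to every $2$-to-$4$ hypercontractive design, and ours does not. Hypercontractivity is hard to certify \cite{BBH+12,HL19}, and we do not settle whether the optimal rate is efficiently achievable under that assumption alone. Our running time exceeds the input size $nd$ by the matrix multiplication overhead $d^{\omega-2}$. Finally, we have not optimized constants or logarithmic factors, and both are large.

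\subsection{Prior work}

\paragraph{Sum-of-squares.} Certified moment bounds were introduced to robust statistics in \cite{HL18,KSS18}, and applied to regression in \cite{KKM18,BP21}. Diakonikolas, Hopkins, Pensia and Tiegel \cite{DHPT25} proved that every subgaussian distribution is certifiable, by a duality argument resting on Talagrand's generic chaining. Storozhenko \cite{Sto26} treats log-concave distributions. Hopkins and Tiegel \cite{HT26} give dimension-dependent certificates for arbitrary hypercontractive distributions. They also ask whether robust estimators can be made to work with certificates that are faster to compute than SoS proofs.

\paragraph{Fast algorithms.} Nearly-linear time regression with $\kappa$-dependent error appears in \cite{CAT+20,JLST21,ABCS26}. When the covariance is \emph{known}, second moment filtering already gives error $\eps^{3/4}$ \cite{PJL20}, so the difficulty lies in the unknown covariance. The closest work to ours is \cite{CDGW19,LY20}, which robustly estimate the covariance of a \emph{Gaussian} in rectangular matrix multiplication time. That approach treats $XX^\top$ as a vector with bounded covariance. As we explain next, this property fails for subgaussian distributions.

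\paragraph{Tools.} We combine filtering \cite{DKK+17} with matrix multiplicative weights, following Dong, Hopkins and Li \cite{DHL19}. Our linear system solver is a minibatch version of SVRG \cite{JZ13}. The structural theorem uses van Handel's convex order form of Talagrand's comparison theorem \cite{vH25}. It also uses an entropic coupling with strongly log-concave conditional laws, an idea we take from Hua, Song and Tudose \cite{HST26}.

\subsection{Techniques}

The core task is to reweight a whitened sample so that its fourth moment is $O(1)$ in every direction. Let $\cM$ be the operator on symmetric matrices with quadratic form $\mb\mapsto\E(X^\top\mb X)^2$. Outliers that inflate the fourth moment along $v$ make this form large at $vv^\top$. For Gaussian data, $\cM$ has only one large eigenvalue, so such outliers are visible in its spectrum.

Subgaussian data can have many large eigenvalues. Split the coordinates of a Gaussian into blocks in an unknown basis, and multiply each block by an independent bounded random scalar. Then a block of size $b$ contributes an eigenvalue of order $b$. These eigenvalues occur at all scales, they can be far larger than the one caused by the outliers, and they cannot be filtered away.

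\paragraph{A simple certificate.} We show that, up to scaling and a limit, every subgaussian $X$ satisfies $XX^\top=\mq+\ms$, where $\mq$ has bounded covariance and $\ms$ has bounded operator norm. Consequently $\cM\preceq O(1)\cdot\cI+\cK$, where the Gaussian matrix $\mz$ with covariance $\cK$ has $\E\mz^2\preceq O(1)\cdot\id$. The operator $\cK$ may have large eigenvalues, but it is harmless on rank-one matrices, since $(v^\top\mz v)^2\le v^\top\mz^2v$ for unit $v$. The constraint on $\E\mz^2$ is only $d\times d$, so its dual variable is a $d\times d$ density matrix $\mrho$.

\paragraph{A resolvent potential.} For fixed $\mrho$, the best $\cK$ comes from the positive part of a badly scaled indefinite operator, which we cannot afford to compute. Treating the scales of $\mrho$ one at a time would lose a factor growing with $d$ in the error. Instead, we average over the spectral threshold. The averaged objective is \emph{exactly} an integral of log-determinants of well-normalized operators, so it can be differentiated by solving ridge regression problems. One of its gradients gives outlier scores, and the other gives $\cK$. Araki's inequality shows that filtering with these scores decreases the objective geometrically.

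\paragraph{Removing the width.} It remains to update $\mrho$. The natural gain matrix $\E\mz^2$ can have norm polynomial in $d$, which would force polynomially many iterations. We use a bounded function of $\mz$ instead. A Gaussian shift argument shows that this bounded gain still detects every direction whose fourth moment is close to the maximum. Hence $O(\log d)$ updates halve the maximum.

\section{Preliminaries}

\subsection{Notation}

Matrices are in boldface. We write $\Sym^d$ for the symmetric $d\times d$ matrices with the Frobenius inner product. Linear operators on $\Sym^d$ are in calligraphic font, $\cI$ is the identity operator, and $\ip{\cA}{\cA'}:=\Tr(\cA\cA')$. The operator $\mb\otimes\mb$ maps $\mb'$ to $\ip{\mb}{\mb'}\mb$. For a random vector $V$, and for $\mrho\succeq0$, define
\[\cM(V):=\E[VV^\top\otimes VV^\top],\qquad \cW_{\mrho}\mb:=\tfrac12(\mrho\mb+\mb\mrho).\]
Thus $\ip{\mb}{\cM(V)\mb}=\E(V^\top\mb V)^2$ and $\ip{\mb}{\cW_{\mrho}\mb}=\Tr(\mrho\mb^2)$. In an eigenbasis of $\mrho$, the operator $\cW_{\mrho}$ acts entrywise. We write $\Nor(0,\cK)$ for the centered Gaussian on $\Sym^d$ with covariance $\cK$, and $\norm{v}_{\msig}^2:=v^\top\msig v$.

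Weights $w\in\R^n$ always satisfy $0\le w_i\le\frac1n$. Given a set $G\subseteq[n]$, an update from $w$ to $w'\le w$ is \emph{safe for $G$} if $\sum_{i\in G}(w_i-w_i')\le\sum_{i\notin G}(w_i-w_i')$. A sequence of safe updates is safe, and it removes total weight at most $2(n-|G|)/n$.

The notation $\tO$ hides polylogarithmic factors in the problem parameters and the inverse failure probability. We work in exact real arithmetic, with Gaussian sampling at unit cost and $d\times d$ eigendecompositions at cost $O(d^3)$.

\subsection{Tame distributions}

\begin{definition}[tameness]\label{def:tame}
An operator $\cM\succeq0$ on $\Sym^d$ is \emph{$C$-tame} if
\[\ip{\cM}{\cY}\le C(\Tr\cY+\Tr\mrho)\qquad\text{whenever }\mrho\succeq0\text{ and }0\preceq\cY\preceq\cW_{\mrho}.\]
A random vector $V$ is $C$-tame if $\cM(V)$ is.
\end{definition}

Tameness is preserved when $\cM$ decreases in the semidefinite order, its constant is subadditive, and $\cI$ is $1$-tame. We need a few more properties.

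\begin{lemma}\label{lem:tame}
Let $V$ be $C$-tame, and let $\xi$ be a scalar random variable independent of $V$.
\begin{enumerate}
\item $\E\ip{v}{V}^4\le2C$ for all unit $v$.
\item For any matrix $\mt$, not necessarily square, $\mt V$ is $C\normop{\mt}^4$-tame.
\item $\xi V$ is $C\,\E\xi^4$-tame, and $(V,\xi)$ is $O(C+\E\xi^4)$-tame.
\end{enumerate}
Moreover, if $\E UU^\top=\id$ and $\Var(U^\top\mb U)\le C\normf{\mb}^2$ for all $\mb$, where $C\ge1$, then $U$ is $C$-tame.
\end{lemma}
\begin{proof}
For the first item, take $\mrho=vv^\top$ and $\cY=vv^\top\otimes vv^\top$. This is admissible because $(v^\top\mb v)^2\le\norm{\mb v}_2^2$.

For the second, assume $\normop{\mt}=1$ and let $\mathcal T\mb:=\mt\mb\mt^\top$. Given an admissible pair $(\cY,\mrho)$ for $\mt V$, set $\cY':=\mathcal T^*\cY\mathcal T$ and $\mrho':=\mt^\top\mrho\mt$. Then
\[\ip{\mb}{\cY'\mb}\le\Tr(\mrho\mt\mb\mt^\top\mt\mb\mt^\top)\le\Tr(\mrho'\mb^2).\]
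So $(\cY',\mrho')$ is admissible for $V$, and neither trace has increased.

For the third, $\cM(\xi V)=\E\xi^4\cdot\cM(V)$. Next, split $(V,\xi)(V,\xi)^\top$ into the block $VV^\top$, the off-diagonal part, and the corner. By the first item, the last two have second moment operators at most $O(\sqrt C\,\E\xi^2)\cI$ and $\E\xi^4\,\cI$. Hence $\cM((V,\xi))\preceq3\cM((V,0))+O(C+\E\xi^4)\cI$.

Finally, $\cM(U)\preceq C\cI+\id\otimes\id$, and $\ip{\id}{\cY\id}\le\Tr\mrho$.
\end{proof}

The variance condition holds for isotropic product distributions with bounded kurtosis, and for isotropic distributions with a bounded Poincar\'e constant. By a recent theorem of Letwin \cite{Let26} (see also \cite{Sto26}), it holds with an absolute constant for all isotropic log-concave distributions. Items 2 and 3 extend tameness, after whitening, to affine images of these distributions.

\subsection{Statistical model and regularity}

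A sample is \emph{$\eps$-corrupted} if it is obtained from $n$ independent draws by replacing at most $\eps n$ of them, possibly after inspecting all the draws.

\begin{model}[linear regression]\label{model}
We have $y=\ip{\st}{X}+\nu$, with $\nu$ independent of $X$. For a constant $C\ge1$:
\begin{enumerate}
\item $\msig:=\E XX^\top$ satisfies $\mu\id\preceq\msig\preceq L\id$, and $\msig^{-1/2}X$ is $C$-tame.
\item $\E\nu=0$, $\E\nu^2\le\sigma^2$ and $\E\nu^4\le C\sigma^4$.
\item $\norm{\st}_{\msig}\le R_0$.
\end{enumerate}
As in \cite{JLST21}, the algorithm knows $\eps,\mu,L,\sigma,R_0$ and $C$. We write $\kappa:=L/\mu$.
\end{model}

Outside Section~\ref{sec:filter}, the notation $O(\cdot)$ may hide dependence on $C$. We use the following regularity properties of clean samples, which are proved in Appendix~\ref{app:sample}.

\begin{proposition}\label{prop:sample}
Let $V\in\R^d$ be $C$-tame, and let $U=cV$ for a random variable $c$ with $|c|\le1$. Let $(V_i,U_i)_{i\in[n]}$ be independent copies, where $n$ is at least a sufficiently large constant times $d^2\log(2d)/\eps+d/\eps^{3/2}$. Set $R:=d\sqrt{200C/\eps}$ and $G_0:=\{i:\norm{V_i}_2^2\le R\}$. With probability at least $0.96$, we have $|G_0|\ge(1-\eps)n$, and every $G\subseteq G_0$ with $|G|\ge(1-3\eps)n$ satisfies:
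\begin{enumerate}
\item $\frac1n\sum_{i\in G}V_iV_i^\top\otimes V_iV_i^\top$ is $(2C+2)$-tame;
\item $\normop{\frac1n\sum_{i\in G}V_iV_i^\top-\E VV^\top}=O(\sqrt\eps)$;
\item $\norm{\frac1n\sum_{i\in G}U_i-\E U}_2=O(\eps^{3/4})$.
\end{enumerate}
\end{proposition}

\section{Subgaussian distributions are tame}

Call $X$ \emph{$1$-subgaussian} if $\Pr[|\ip{v}{X}|>t]\le2e^{-t^2/2}$ for all unit $v$ and all $t\ge0$. In this section, $g$ is a standard Gaussian vector in $\R^d$. We use two known results.

\begin{fact}[\cite{vH25}]\label{fact:cx}
There is an absolute constant $c>0$ such that every centered $1$-subgaussian $X$ satisfies $\E h(cX)\le\E h(g)$ for all convex $h:\R^d\to\R$.
\end{fact}

\begin{fact}[\cite{BL76}]\label{fact:bl}
If $h$ is convex, the distribution with density proportional to $\exp(-\frac12\norm{y}_2^2-h(y))$ has covariance at most $\id$.
\end{fact}

\begin{theorem}\label{thm:subg}
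Every $1$-subgaussian random vector is $C$-tame for an absolute constant $C$.
\end{theorem}
\begin{proof}
Multiplying $X$ by an independent random sign centers it and does not change $\cM(X)$. By Fact~\ref{fact:cx} and rescaling, it suffices to prove that $X$ is $4$-tame whenever $\E h(X)\le\E h(g)$ for all convex $h$.

By Jensen's inequality, this hypothesis passes to conditional expectations of $X$ on finite partitions. Such conditional expectations converge to $X$ in $L^4$ along a suitable sequence of partitions, and $4$-tameness is a closed condition on $\cM$. So we may assume that $X=x_j$ with probability $p_j>0$, for $j\in[k]$.

\emph{A coupling.} For $u_j\in\R^d$ and $c_j\in\R$, define
\[h(y):=\log\sum_jp_je^{\ip{u_j}{y}+c_j},\qquad\Lambda(u,c):=\E h(g)-\sum_jp_j(\ip{u_j}{x_j}+c_j).\]
The function $h$ is convex, and $h(x_j)\ge\log p_j+\ip{u_j}{x_j}+c_j$. Since $\E h(g)\ge\E h(X)$, we get $\Lambda\ge\sum_jp_j\log p_j$. As $\Lambda$ is smooth and bounded below, there is a sequence of points $(u,c)$ along which $\nabla\Lambda\to0$.

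At any $(u,c)$, define a random index $J$ by $\Pr[J=j\mid g=y]=p_je^{\ip{u_j}{y}+c_j-h(y)}$. Then
\[\partial_{c_j}\Lambda=\Pr[J=j]-p_j,\qquad\nabla_{u_j}\Lambda=\E[g\,\mathbf 1_{J=j}]-p_jx_j.\]
Hence, along our sequence, the atoms and weights of $X':=\E[g\mid J]$ converge to those of $X$. It suffices to show that each $X'$ is $4$-tame.

\emph{The decomposition.} Given $J=j$, the density of $g$ is proportional to $\exp(-\frac12\norm{y}_2^2+\ip{u_j}{y}-h(y))$. By Fact~\ref{fact:bl}, the matrix $\ms:=\id-\Cov(g\mid J)$ satisfies $0\preceq\ms\preceq\id$. With $\mq:=\E[gg^\top-\id\mid J]$, we have $X'X'^\top=\mq+\ms$.

Let $0\preceq\cY\preceq\cW_{\mrho}$. The covariance of $gg^\top$ is $2\cI$, so Jensen's inequality gives $\E\ip{\mq}{\cY\mq}\le2\Tr\cY$. Also $\ip{\ms}{\cY\ms}\le\Tr(\mrho\ms^2)\le\Tr\mrho$. Therefore $\ip{\cM(X')}{\cY}\le4\Tr\cY+2\Tr\mrho$.
\end{proof}

\section{Robustly decreasing the fourth moment}\label{sec:filter}

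This section develops our main subroutine. We are given points $z_1,\dots,z_n\in\R^d$, and we write
\[\cM_w:=\sum_iw_i\,z_iz_i^\top\otimes z_iz_i^\top,\qquad m_4(w):=\max_{\norm{v}_2=1}\sum_iw_i\ip{v}{z_i}^4.\]

\begin{assumption}\label{ass:filter}
For known $C\ge1$ and $R\ge\max(d,2)$, and an unknown $G\subseteq[n]$:
\begin{enumerate}
\item $\frac1n\sum_{i\in G}z_iz_i^\top\otimes z_iz_i^\top$ is $C$-tame;
\item $\norm{z_i}_2^2\le R$ whenever $w_i>0$, and $\sum_iw_iz_iz_i^\top\preceq\beta\id$ for a known $\beta=O(1)$.
\end{enumerate}
\end{assumption}

This assumption is preserved when weights decrease. We fix the parameters
\[\lam:=20C,\qquad c_0:=\tfrac1{3000},\qquad C_0:=4\cdot10^6,\]
and we let $p$ be the smallest even integer with $p\ge\max(4,\log_2(2R^2))$.

\subsection{A potential function}

For $x\ge0$ let
\[\psi(x):=\frac1p\log(1+x^p),\qquad\chi(x):=x\psi'(x)=\frac{x^p}{1+x^p}.\]
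Given operators $\cM\succeq0$ and $\cW\succ0$, and $s>0$, put $\cN_s:=\lam\cI+s\cW^{-1}$ and $\cM_s:=\cN_s^{-1/2}\cM\cN_s^{-1/2}$. Define
\begin{align}
F&:=\int_0^\infty\Tr\psi(\cM_s)\,ds,\notag\\
\cY&:=\int_0^\infty\cN_s^{-1/2}\psi'(\cM_s)\cN_s^{-1/2}\,ds,\label{eq:Y}\\
\cK&:=\int_0^\infty s\,\cW^{-1}\cN_s^{-1/2}\chi(\cM_s)\cN_s^{-1/2}\cW^{-1}\,ds.\label{eq:K}
\end{align}
The integrands are bounded near $s=0$ and are $O(s^{-p})$ at infinity. Differentiating under the integral sign shows that $\cY=\nabla_{\cM}F$ and $\cK=\nabla_{\cW}F$. Both are positive semidefinite.

\begin{lemma}\label{lem:potential}
The following hold.
\begin{enumerate}
\item $\cY\preceq2\cW$ and $F\le2\ip{\cM}{\cW}$.
\item $\cM\preceq2\lam\cI+4\cK$ and $\ip{\cK}{\cW}=F$.
\item $\ip{\cM}{\cY}\ge F+\frac\lam2\Tr\cY-2^{1-p}\ip{\cM}{\cW}$.
\end{enumerate}
\end{lemma}
\begin{proof}
For a symmetric operator $\mathcal B$, let
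\[f(\mathcal B,\cW):=\max_{0\preceq\cA\preceq\cW}\ip{\mathcal B}{\cA}=\Tr\big(\cW^{1/2}\mathcal B\cW^{1/2}\big)_+.\]
Fix $a>0$. By Sylvester's law of inertia, the number of eigenvalues of $\cM_s$ above $a$ is the number of positive eigenvalues of $\cM-a\lam\cI-as\cW^{-1}$. This in turn is the number of eigenvalues of $\cW^{1/2}(\cM-a\lam\cI)\cW^{1/2}$ above $as$. Integrating this count over $s$ gives $f(\cM-a\lam\cI,\cW)/a$. Since $\psi(x)=\int_0^x\psi'(a)\,da$, we obtain
\begin{equation}\label{eq:identity}
F=\int_0^\infty\frac{\psi'(a)}a\,f(\cM-a\lam\cI,\cW)\,da.
\end{equation}
The weight $\psi'(a)/a=a^{p-2}/(1+a^p)$ has total integral at most $\frac1{p-1}+1\le2$. Its integral over $[1,2]$, call it $\alpha$, is at least $\int_1^2\frac{da}{2a^2}=\frac14$.

Let $\Delta\succeq0$ and $t>0$. We have $f(\mathcal B+t\Delta,\cW)\le f(\mathcal B,\cW)+t\ip{\Delta}{\cW}$. So \eqref{eq:identity} gives $\ip{\cY}{\Delta}\le2\ip{\cW}{\Delta}$, that is, $\cY\preceq2\cW$. The bound on $F$ follows from $f(\cM-a\lam\cI,\cW)\le\ip{\cM}{\cW}$.

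Next, $f(\mathcal B,\cW+t\Delta)\ge f(\mathcal B,\cW)+t\max(0,\ip{\mathcal B}{\Delta})$, because we may add $t\Delta$ to the maximizer. Use the second term of the maximum for $a\in[1,2]$, and the first term elsewhere. This gives $\ip{\cK}{\Delta}\ge\alpha\ip{\cM-2\lam\cI}{\Delta}$. Hence $\cM-2\lam\cI\preceq\cK/\alpha\preceq4\cK$. By \eqref{eq:identity}, $F$ is homogeneous of degree one in $\cW$, so $\ip{\cK}{\cW}=F$.

For the last item, insert $\cN_s=\lam\cI+s\cW^{-1}$ to get
\[\ip{\cM}{\cY}=\int_0^\infty\ip{\cN_s^{-1/2}\chi(\cM_s)\cN_s^{-1/2}}{\cN_s}\,ds=\lam\int_0^\infty\ip{\chi(\cM_s)}{\cN_s^{-1}}\,ds+F.\]
Considering $x\ge\frac12$ and $x<\frac12$ separately shows that $\psi'(x)\le2\chi(x)+2^{2-p}x$. Since $\int_0^\infty\cN_s^{-2}ds=\cW/\lam$,
\[\Tr\cY=\int_0^\infty\ip{\psi'(\cM_s)}{\cN_s^{-1}}\,ds\le2\int_0^\infty\ip{\chi(\cM_s)}{\cN_s^{-1}}\,ds+\frac{2^{2-p}}\lam\ip{\cM}{\cW}.\]
Combining the last two displays proves the claim.
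\end{proof}

The next lemma says that a decrease of $\cM$, however large, achieves a $\frac1p$ fraction of the progress predicted by the gradient.

\begin{lemma}\label{lem:descent}
If $0\preceq\cM'\preceq\cM$, then $F(\cM',\cW)\le F(\cM,\cW)-\frac1p\ip{\cM-\cM'}{\cY}$, where $\cY$ is evaluated at $(\cM,\cW)$.
\end{lemma}
\begin{proof}
Fix $s$, and let $\cA:=\cM_s$ and $\cA':=\cM'_s$. Write $\cA'=\cA^{1/2}(\cI-\cE)\cA^{1/2}$ with $0\preceq\cE\preceq\cI$. By Araki's inequality \cite{Ara90}, the eigenvalues of $(\cA')^p$ are log-majorized by those of $\cA^{p/2}(\cI-\cE)^p\cA^{p/2}$. The function $t\mapsto\log(1+e^t)$ is convex and increasing, and $(\cI-\cE)^p\preceq\cI-\cE$. Therefore
\[\log\det(\cI+(\cA')^p)\le\log\det(\cI+\cA^p-\cA^{p/2}\cE\cA^{p/2})\le\log\det(\cI+\cA^p)-\ip{\chi(\cA)}{\cE},\]
where the second step is concavity of $\log\det$. Finally, $\ip{\chi(\cA)}{\cE}=\ip{\psi'(\cA)}{\cA-\cA'}$. Divide by $p$ and integrate over $s$.
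\end{proof}

From now on we take $\cM=\cM_w$ and $\cW=\cW_{\mrho}$, where $\Tr\mrho=1$ and $\mrho\succeq\frac1{2d}\id$. Then $\ip{\cM_w}{\cW_{\mrho}}\le R^2$, so the last term in Lemma~\ref{lem:potential}.3 has magnitude at most $1$. For $\Gamma\ge1$, define \emph{scores} and a \emph{gain matrix} by
\[\tau_i:=\ip{z_iz_i^\top}{\cY\,z_iz_i^\top},\qquad\mg:=\E_{\mz\sim\Nor(0,\cK)}\big[\mz^2(\Gamma\id+\mz^2)^{-1}\big].\]
These quantities can be estimated quickly. We prove this in Appendix~\ref{app:est}.

\begin{proposition}\label{prop:est}
Under Assumption~\ref{ass:filter}.2, there is an algorithm $\Est(w,\mrho,\Gamma)$ that runs in time $\tO((n+R^2)d^{\omega-1})$ and returns $\hat F$, scores $\hat\tau_i\ge0$, and a matrix $0\preceq\hat\mg\preceq\id$. With probability $1-\delta$, for all $i$ with $w_i>0$,
\[|\hat F-F|\le0.1F+0.01,\qquad|\hat\tau_i-\tau_i|\le0.1\tau_i+0.01,\qquad\normop{\hat\mg-\mg}\le\frac{c_0}{20}.\]
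\end{proposition}

\subsection{Filtering against a fixed density matrix}

We now state the algorithm, and analyze its loops from the inside out. Until Section~\ref{ssec:ff}, we assume that every call to $\Est$ succeeds.

\begin{algorithm}[ht]
\caption{$\FF(\{z_i\},w,C,R)$}\label{alg:ff}
\begin{algorithmic}[1]
\STATE $\Gamma\gets R^2$
\WHILE{$\Gamma\ge C_0C$}
\STATE $\mh\gets0$
\FOR{$N:=\lceil2c_0^{-1}\log(2d)\rceil$ iterations}
\STATE $\mrho\gets\frac12e^{\mh}/\Tr e^{\mh}+\frac1{2d}\id$, \quad $(\hat F,\hat\tau,\hat\mg)\gets\Est(w,\mrho,\Gamma)$
\WHILE{$\hat F>24C$}
\STATE $S\gets\sum_iw_i\hat\tau_i$; find $t\ge0$ with $\sum_iw_ie^{-t\hat\tau_i}\hat\tau_i\in[\frac S4,\frac S2]$
\STATE $w_i\gets w_ie^{-t\hat\tau_i}$ for all $i$, \quad $(\hat F,\hat\tau,\hat\mg)\gets\Est(w,\mrho,\Gamma)$
\ENDWHILE
\STATE $\mh\gets\mh+\hat\mg$
\ENDFOR
\STATE $\Gamma\gets\Gamma/2$
\ENDWHILE
\RETURN $w$
\end{algorithmic}
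\end{algorithm}

\begin{lemma}\label{lem:inner}
Under Assumption~\ref{ass:filter}, every update in the innermost loop is safe for $G$. The loop ends after $O(p\log R)$ iterations, and then $F\le27C$.
\end{lemma}
\begin{proof}
If $\hat F\le24C$ then $F\le27C$. Suppose instead that $\hat F>24C$, so that $F\ge21C$.

\emph{Safety.} By Lemma~\ref{lem:potential}.1, $\cY\preceq\cW_{2\mrho}$. So tameness gives
\[\sum_{i\in G}w_i\hat\tau_i\le1.1C(\Tr\cY+2)+0.01.\]
By Lemma~\ref{lem:potential}.3 and the choice $\lam=20C$,
\[S\ge0.9\ip{\cM_w}{\cY}-0.01\ge0.9F+9C\Tr\cY-0.91.\]
Since $F\ge21C$ and $C\ge1$, these bounds imply $\sum_{i\in G}w_i\hat\tau_i\le S/8$ and $S\ge0.85F$.

Consider the path $w_i(t')=w_ie^{-t'\hat\tau_i}$ for $t'\in[0,t]$. Along it, the total weight decreases at rate $\sum_iw_i(t')\hat\tau_i\ge S/4$, while the weight on $G$ decreases at rate at most $S/8$. Hence the update is safe.

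\emph{Progress.} The new weights $w'$ satisfy $\sum_i(w_i-w_i')\hat\tau_i\ge S/2$. Thus $\sum_i(w_i-w'_i)\tau_i\ge(S/2-0.01)/1.1\ge F/3$. By Lemma~\ref{lem:descent}, $F$ shrinks by a factor of $1-\frac1{3p}$. Initially $F\le2R^2$, which gives the iteration bound.

\emph{Finding $t$.} At $t=1$, the sum in Line 7 is at most $1/e\le S/4$. The valid values of $t$ form an interval of length at least $\log2/\max_{i:w_i>0}\hat\tau_i=\Omega(R^{-2})$. So $O(\log R)$ steps of bisection suffice.
\end{proof}

\subsection{Halving the fourth moment}

The next lemma is the reason a bounded gain matrix is enough.

\begin{lemma}\label{lem:gain}
Suppose $m_4(w)\le\Gamma$ and $\Gamma\ge200\lam$. Then every unit $v$ with $\sum_iw_i\ip{v}{z_i}^4\ge\Gamma/2$ satisfies $v^\top\mg v\ge c_0$.
\end{lemma}
\begin{proof}
We first find a matrix that is large at $v$, is bounded in operator norm, and is a cheap shift for $\Nor(0,\cK)$. Let $m:=\sum_iw_i\ip{v}{z_i}^4$ and $\mb_0:=\cM_w(vv^\top)/\sqrt m$. By Cauchy--Schwarz, $\ip{\mb_0}{\mb}^2\le\ip{\mb}{\cM_w\mb}$ for every $\mb$. Taking $\mb$ of rank one gives $\normop{\mb_0}\le\sqrt\Gamma$. Also $v^\top\mb_0v=\sqrt m$.

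Write $\mb_0=(2\lam\cI+4\cK)\mU$. Taking $\mb=\mU$ and using Lemma~\ref{lem:potential}.2, we get $\ip{\mb_0}{\mU}^2\le\ip{\mb_0}{\mU}$. That is,
\[2\lam\normf{\mU}^2+4\ip{\mU}{\cK\mU}\le1.\]
Set $\mb_1:=4\cK\mU$. Then $\normf{\mb_0-\mb_1}\le\sqrt{2\lam}\le0.1\sqrt\Gamma$, and hence
\begin{equation}\label{eq:shift}
\normop{\mb_1}\le1.1\sqrt\Gamma,\qquad v^\top\mb_1v\ge0.6\sqrt\Gamma.
\end{equation}

Let $E$ be the set of $\mz\in\Sym^d$ with $v^\top\mz^2(\Gamma\id+\mz^2)^{-1}v\ge\frac1{49}$. We claim that for every $\mz$, at least one of $\mz$ and $\mz':=\mz+\mb_1$ lies in $E$. Rescale so that $\Gamma=1$, and suppose neither does. The vector $u:=(\id+\mz^2)^{-1}v$ has norm at most $1$, and
\[\norm{v-u}_2^2+\norm{\mz u}_2^2=v^\top\mz^2(\id+\mz^2)^{-1}v<\tfrac1{49}.\]
The same holds for $u':=(\id+\mz'^2)^{-1}v$ and $\mz'$. Then $|u^\top\mb_1u'|\le\norm{\mz'u'}_2+\norm{\mz u}_2<\frac27$. Also $|u^\top\mb_1u'-v^\top\mb_1v|\le\frac{2.2}7$. So $v^\top\mb_1v<0.6$, contradicting \eqref{eq:shift}.

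Now let $\mz\sim\Nor(0,\cK)$ and $P:=\Pr[\mz\in E]$. The likelihood ratio of $\mz+\mb_1$ with respect to $\mz$ has second moment $\exp(16\ip{\mU}{\cK\mU})\le e^4$. By Cauchy--Schwarz, $\Pr[\mz+\mb_1\in E]\le e^2\sqrt P$. The claim gives $P+e^2\sqrt P\ge1$, so $P\ge\frac1{60}$. Therefore $v^\top\mg v\ge\frac1{60\cdot49}\ge c_0$.
\end{proof}

\begin{lemma}\label{lem:halve}
If $m_4(w)\le\Gamma$ at the start of an iteration of the outermost loop, then $m_4(w)\le\Gamma/2$ at its end.
\end{lemma}
\begin{proof}
Consider an execution of Line 10, and let $\boldsymbol\pi:=e^{\mh}/\Tr e^{\mh}$, so that $\boldsymbol\pi\preceq2\mrho$. By Lemmas~\ref{lem:potential}.2 and~\ref{lem:inner},
\[\ip{\mrho}{\mg}\le\frac{\E\Tr(\mrho\mz^2)}\Gamma=\frac{\ip{\cK}{\cW_{\mrho}}}\Gamma=\frac F\Gamma\le\frac{27}{C_0}.\]
Hence $\ip{\boldsymbol\pi}{\hat\mg}\le54/C_0+c_0/20\le c_0/10$. The Golden--Thompson inequality and $e^{\hat\mg}\preceq\id+2\hat\mg$ show that $\log\Tr e^{\mh}$ increases by at most $c_0/5$. So after $N$ iterations, $\lam_{\max}(\mh)\le\log d+Nc_0/5$.

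Suppose that some unit $v$ has fourth moment above $\Gamma/2$ under the final weights. Weights only decrease, so Lemma~\ref{lem:gain} applies to $v$ at each of the $N$ executions of Line 10. Thus $v^\top\mh v\ge0.95Nc_0$. This contradicts the upper bound, because $0.75Nc_0>\log d$.
\end{proof}

\subsection{Full filter}\label{ssec:ff}

\begin{theorem}\label{thm:filter}
Under Assumption~\ref{ass:filter}, with probability $1-\delta$, $\FF$ returns $w'\le w$ such that the update from $w$ to $w'$ is safe for $G$ and $m_4(w')\le C_0C$. It runs in time $\tO((n+R^2)d^{\omega-1})$.
\end{theorem}
\begin{proof}
Initially $m_4(w)\le R^2$. By Lemma~\ref{lem:halve}, the bound $m_4(w)\le\Gamma$ is an invariant, and $\Gamma<C_0C$ on exit. Safety follows from Lemma~\ref{lem:inner}. There are $O(\log^4R)$ calls to $\Est$, and we take a union bound over them. Each matrix exponential costs $O(d^3)=O(R^2d)$.
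\end{proof}

\section{Linear regression}

\subsection{Removing the condition number}

The filter controls fourth moments in the coordinates it is given. To make its guarantee affine-invariant, we alternate it with whitening. For points $x_i$, write $\msig_w:=\sum_iw_ix_ix_i^\top$.

\begin{assumption}\label{ass:whiten}
There are an unknown matrix $\mu\id\preceq\msig\preceq L\id$ and an unknown set $G$ with $|G|\ge(1-3\eps)n$, for which the points $\bar x_i:=\msig^{-1/2}x_i$ satisfy the following. The parameters $\mu,L$, $R\ge d$ and $1\le C_1=O(1)$ are known.
\begin{enumerate}
\item $\norm{\bar x_i}_2^2\le R$ for all $i\in G$.
\item $\frac1n\sum_{i\in G}\bar x_i\bar x_i^\top\otimes\bar x_i\bar x_i^\top$ is $C_1$-tame.
\item $\normop{\frac1n\sum_{i\in G}\bar x_i\bar x_i^\top-\id}\le C_1\sqrt\eps$.
\end{enumerate}
\end{assumption}

\begin{algorithm}[ht]
\caption{$\Whiten(\{x_i\})$}
\begin{algorithmic}[1]
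\STATE $w_i\gets\frac1n$ if $\norm{x_i}_2^2\le LR$, and $w_i\gets0$ otherwise
\FOR{$\lceil\log_4(3\kappa R)\rceil+1$ rounds}
\STATE $z_i\gets\msig_w^{-1/2}x_i$ for all $i$; set $w_i\gets0$ whenever $\norm{z_i}_2^2>2R$
\STATE $w\gets\FF(\{z_i\},w,4C_1,2R)$
\ENDFOR
\RETURN $w$
\end{algorithmic}
\end{algorithm}

\begin{proposition}\label{prop:whiten}
Suppose Assumption~\ref{ass:whiten} holds and $\eps$ is at most a sufficiently small constant. With probability $1-\delta$, $\Whiten$ runs in time $\tO((n+R^2)d^{\omega-1})$ and returns $w$ with
\[\sum_i\Big(\frac1n-w_i\Big)\le6\eps,\qquad\Big\lVert\sum_iw_i\bar x_i\bar x_i^\top-\id\Big\rVert_{\mathrm{op}}=O(\sqrt\eps),\qquad\max_{\norm{v}_2=1}\sum_iw_i\ip{v}{\bar x_i}^4=O(1).\]
\end{proposition}
\begin{proof}
We show by induction that all updates are safe for $G$. This implies the first bound. Line 1 removes no point of $G$.

Suppose all updates so far were safe. Then at most $3\eps$ weight has been removed from $G$. By Lemma~\ref{lem:tame}.1, Cauchy--Schwarz, and Assumption~\ref{ass:whiten}.3,
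\begin{equation}\label{eq:lower}
\msig_w\succeq\big(1-C_1\sqrt\eps-\sqrt{6C_1\eps}\big)\msig\succeq\tfrac12\msig.
\end{equation}
So $z_i=\mt\bar x_i$ for a matrix with $\normop{\mt}^2\le2$. Line 3 therefore removes no point of $G$. By Lemma~\ref{lem:tame}.2, Assumption~\ref{ass:filter} holds with parameters $4C_1$, $2R$ and $\beta=1$. By Theorem~\ref{thm:filter}, Line 4 is safe, and its output $w'$ satisfies
\begin{equation}\label{eq:fourth}
\sum_iw_i'\ip{v}{x_i}^4\le4C_0C_1(v^\top\msig_wv)^2\qquad\text{for all }v.
\end{equation}

Now apply Cauchy--Schwarz and \eqref{eq:fourth} to the points outside $G$, whose total weight is at most $3\eps$. This gives
\[\msig_{w'}\preceq(1+\gamma)\msig+\gamma\msig_w,\qquad\text{where }\gamma=O(\sqrt\eps)\le\tfrac14.\]
After Line 1 we have $\msig_w\preceq\kappa R\,\msig$. So at the start of the last round, $\msig_w\preceq2\msig$. The last round yields $\msig_{w'}\preceq(1+3\gamma)\msig$, and the remaining claims follow from \eqref{eq:lower} and \eqref{eq:fourth}.
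\end{proof}

\begin{corollary}\label{cor:mean}
Let $X$ have mean $m$ and covariance $\msig$, where $\mu\id\preceq\msig\preceq L\id$ and $\norm{m}_{\msig^{-1}}\le R_0$. Suppose $\msig^{-1/2}(X-m)$ is $C$-tame, and let $\eps$ be at most a small constant depending on $C$. Given $n=O(d^2\log(2d)/\eps+d/\eps^{3/2})$ $\eps$-corrupted samples, we can compute in time $\tO(nd^{\omega-1})$ estimates that, with probability $\frac9{10}$, satisfy
\[\norm{\hat m-m}_{\msig^{-1}}=O(\eps^{3/4}),\qquad\normop{\msig^{-1/2}\hat\msig\msig^{-1/2}-\id}=O(\sqrt\eps).\]
\end{corollary}
\begin{proof}
The vector $V:=(\msig^{-1/2}(X-m),1)$ has identity second moment, and it is $O(1)$-tame by Lemma~\ref{lem:tame}.3. The vector $(X/\sqrt L,1)$ is a linear image of $V$, and its second moment has eigenvalues between $1/\mathrm{poly}(\kappa,1+R_0)$ and $\mathrm{poly}(\kappa,1+R_0)$. Apply Proposition~\ref{prop:sample} with $U=V$, and let $G$ be the set of uncorrupted indices in $G_0$. Then Assumption~\ref{ass:whiten} holds for the points $(X_i/\sqrt L,1)$.

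Run $\Whiten$ on these points, and output the weighted mean and covariance of the $X_i$. The sum $\sum_iw_iV_i$ differs from $\frac1n\sum_{i\in G}V_i$ by the weight removed from $G$ and by the weight remaining outside $G$. Each of these parts has mass $O(\eps)$ and fourth moments $O(1)$. By H\"older's inequality, each contributes $O(\eps^{3/4})$. Proposition~\ref{prop:sample}.3 now gives the bound for $\hat m$, and the second moment bound in Proposition~\ref{prop:whiten} gives the bound for $\hat\msig$.
\end{proof}

\subsection{Full algorithm}

Whitening the joint vector $(X,y)$ already gives error $O(\sigma\sqrt\eps)$. One more pass of the filter, applied to the gradients, gives the optimal rate. Below, $\msig_w:=\sum_iw_iX_iX_i^\top$ and $\mathsf{LS}(w):=\msig_w^{-1}\sum_iw_iy_iX_i$. The values $C_1=O(1)$ and $R=O(d/\sqrt\eps)$ are fixed in the proof.

\begin{algorithm}[ht]
\caption{$\Reg(\{(X_i,y_i)\})$}
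\begin{algorithmic}[1]
\STATE Add an independent uniform element of $\{\pm\sigma\}$ to each $y_i$
\STATE $w\gets\Whiten(\{(X_i/\sqrt L,\,y_i/\sigma)\})$, \quad $\theta_1\gets\mathsf{LS}(w)$
\STATE $r_i\gets y_i-\ip{\theta_1}{X_i}$ and $z_i\gets(r_i/\sigma)\,\msig_w^{-1/2}X_i$ for all $i$
\STATE Set $w_i\gets0$ whenever $\norm{z_i}_2^2>2R$
\STATE $w'\gets\FF(\{z_i\},w,4C_1,2R)$
\RETURN $\hat\theta:=\mathsf{LS}(w')$
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:main}
In Model~\ref{model}, let $\eps$ be at most a sufficiently small constant. Let $n$ be at least a sufficiently large constant times $d^2\log(2d)/\eps+d/\eps^{3/2}$. Both constants depend only on $C$. Given $n$ $\eps$-corrupted samples, with probability at least $\frac9{10}$, $\Reg$ returns $\hat\theta$ with
\[\norm{\hat\theta-\st}_{\msig}=O(\sigma\eps^{3/4}).\]
Its running time is $nd^{\omega-1}\cdot\mathrm{polylog}(n,\kappa,R_0/\sigma)$. By Theorem~\ref{thm:subg}, this covers every subgaussian design.
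\end{theorem}
\begin{proof}
Absorb the signs added in Line 1 into the noise $\nu$. Its variance $s^2$ then lies in $[\sigma^2,2\sigma^2]$, and $\E\nu^4=O(\sigma^4)$. For every index $i$, corrupted or not, let $\nu_i:=y_i-\ip{\st}{X_i}$.

\emph{Regularity.} By Lemma~\ref{lem:tame}.3, the vectors
\[V:=(\msig^{-1/2}X,\ \nu/s),\qquad V':=(1+|\nu|/\sigma)\,\msig^{-1/2}X\]
are $O(1)$-tame, and $\E VV^\top=\id$. Apply Proposition~\ref{prop:sample} to $V$. Apply it also to $V'$, with $U=(\nu/\sigma)\msig^{-1/2}X$, which has mean zero. Both conclusions hold with probability at least $0.92$. Let $G$ be the set of uncorrupted indices that lie in both sets $G_0$, so that $|G|\ge(1-3\eps)n$. Let $C_1$ and $R$ be large enough for both applications. Then
\begin{equation}\label{eq:good}
\Big\lVert\frac1n\sum_{i\in G}\nu_i\msig^{-1/2}X_i\Big\rVert_2=O(\sigma\eps^{3/4}),\qquad\max_{\norm{v}_{\msig}=1}\frac1n\sum_{i\in G}\nu_i^4\ip{v}{X_i}^4=O(\sigma^4).
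\end{equation}
We run the two randomized subroutines with failure probability $0.01$ each, and assume that they succeed.

\emph{First stage.} The vector $(X/\sqrt L,y/\sigma)$ is a linear image of $V$. The linear map and its inverse have norm $\mathrm{poly}(\kappa,1+R_0/\sigma)$. So Assumption~\ref{ass:whiten} holds in Line 2, with whitened points equal to the $V_i$ up to a rotation. By Proposition~\ref{prop:whiten}, for all $v$ with $\norm{v}_{\msig}=1$,
\begin{equation}\label{eq:stage1}
\sum_iw_i\ip{v}{X_i}^4=O(1),\qquad\sum_iw_i\nu_i^4=O(\sigma^4),\qquad\Big|\sum_iw_i\nu_i\ip{v}{X_i}\Big|=O(\sigma\sqrt\eps).
\end{equation}
Also $(1-O(\sqrt\eps))\msig\preceq\msig_w\preceq(1+O(\sqrt\eps))\msig$. Since $\theta_1-\st=\msig_w^{-1}\sum_iw_i\nu_iX_i$, the vector $u:=\st-\theta_1$ satisfies $\norm{u}_{\msig}=O(\sigma\sqrt\eps)$.

\emph{Second stage.} We have $r_i=\nu_i+\ip{u}{X_i}$. Let $G':=\{i\in G:|\ip{u}{X_i}|\le\sigma\}$. Markov's inequality and the fourth moment bound on $G$ give $|G\setminus G'|=O(\eps^2n)$.

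For $i\in G'$ we have $|r_i|\le|\nu_i|+\sigma$. Hence $z_i=c_i\mt V_i'$, where $|c_i|\le1$ and $\normop{\mt}^2\le2$. So Line 4 removes no point of $G'$, and $\frac1n\sum_{i\in G'}z_iz_i^\top\otimes z_iz_i^\top$ is $4C_1$-tame. By \eqref{eq:stage1} and Cauchy--Schwarz, $\sum_iw_iz_iz_i^\top\preceq O(1)\id$. Thus Theorem~\ref{thm:filter} applies with the good set $G'$. It gives
\begin{equation}\label{eq:stage2}
\sum_i\Big(\frac1n-w_i'\Big)=O(\eps),\qquad\max_{\norm{v}_{\msig}=1}\sum_iw_i'r_i^4\ip{v}{X_i}^4=O(\sigma^4).
\end{equation}
Together with the first bound in \eqref{eq:stage1}, this also gives $\msig_{w'}\succeq\frac12\msig$.

\emph{Error.} Since $\hat\theta-\st=\msig_{w'}^{-1}\sum_iw_i'\nu_iX_i$, it suffices to bound $\sum_iw_i'\nu_i\ip{v}{X_i}$ for $\norm{v}_{\msig}=1$. This sum equals
\[\frac1n\sum_{i\in G}\nu_i\ip{v}{X_i}-\sum_{i\in G}\Big(\frac1n-w_i'\Big)\nu_i\ip{v}{X_i}+\sum_{i\notin G}w_i'r_i\ip{v}{X_i}-\sum_{i\notin G}w_i'\ip{u}{X_i}\ip{v}{X_i}.\]
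The first term is $O(\sigma\eps^{3/4})$ by \eqref{eq:good}. The second and third terms involve total weight $O(\eps)$. By H\"older's inequality, with \eqref{eq:good} and \eqref{eq:stage2} respectively, they are $O(\sigma\eps^{3/4})$. By H\"older's inequality and \eqref{eq:stage1}, the last term is $O(\sqrt\eps\norm{u}_{\msig})=O(\sigma\eps)$.

\emph{Runtime.} We have $R^2=O(d^2/\eps)=O(n)$. The bound follows from Proposition~\ref{prop:whiten} and Theorem~\ref{thm:filter}.
\end{proof}

\appendix

\section{Deferred proofs}

\subsection{Proof of Proposition~\ref{prop:sample}}\label{app:sample}

We use four events, each of which fails with probability at most $0.01$.

By Lemma~\ref{lem:tame}.1, $\E\norm{V}_2^4\le2Cd^2$. Hence $\Pr[\norm{V}_2^2>R]\le\eps/100$, and Markov's inequality gives $|G_0|\ge(1-\eps)n$.

Let $\mathcal L:=\cM(V)+\cI$. Consider the independent operators $\mathbf 1_{i\in G_0}\,\mathcal L^{-1/2}(V_iV_i^\top\otimes V_iV_i^\top)\mathcal L^{-1/2}$. They are positive semidefinite, have norm at most $R^2$, and have mean at most $\cI$. By the matrix Chernoff bound \cite{Tro12}, their average is at most $2\cI$, except with probability $d^2(e/4)^{n/R^2}\le0.01$. Since $2\mathcal L$ is $(2C+2)$-tame, item 1 follows for every subset of $G_0$. In particular, the empirical fourth moments on $G_0$ are $O(1)$.

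By H\"older's inequality, truncating to $\norm{V}_2^2\le R$ changes $\E VV^\top$ by $O(\sqrt\eps)$ in operator norm, and changes $\E U$ by $O(\eps^{3/4})$. The average of the truncated $V_iV_i^\top$ has expected squared Frobenius deviation $O(d^2/n)=O(\eps)$. The average of the truncated $U_i$ has expected squared deviation $O(d/n)=O(\eps^{3/2})$. Markov's inequality gives items 2 and 3 for $G=G_0$.

Finally, by H\"older's inequality and the empirical fourth moment bound, deleting at most $3\eps n$ indices changes the two sums by $O(\sqrt\eps)$ and $O(\eps^{3/4})$. \qed

\subsection{Proof of Proposition~\ref{prop:est}}\label{app:est}

Discard the points of weight zero, and rotate the rest into an eigenbasis of $\mrho$. Now $\cW$ and $\cN_s$ act entrywise. For any $k$ points, computing all the values $z_i^\top\mb z_i$, or a sum $\sum_ic_iz_iz_i^\top$, takes time $O(\lceil k/d\rceil d^\omega)$. We will use the bounds
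\[\tfrac1{2d}\cI\preceq\cW\preceq\cI,\qquad\cN_s\succeq\cI,\qquad\normop{\cM_w}\le\min(R^2,\beta R).\]
The bound $\beta R$ holds because $(z^\top\mb z)^2\le R\,z^\top\mb^2z$.

The plan is to sample approximately from $\Nor(0,\cY)$ and $\Nor(0,\cK)$. We proceed in four steps.

\paragraph{Step 1: linear systems.} Let $\cA:=\cI+\cM_s=\cI+\sum_iw_i\mathbf A_i\otimes\mathbf A_i$, where $\mathbf A_i:=\cN_s^{-1/2}z_iz_i^\top$. Then $\normf{\mathbf A_i}\le R$, and $\cI\preceq\cA\preceq\ell\cI$ for $\ell:=1+\beta R$. Write $\norm{x}_{\cA}^2:=\ip{x}{\cA x}$ for $x\in\Sym^d$.

To approximate $x^\star=\cA^{-1}b$, set $\eta:=1/\ell$, $k:=\lceil40R^2/\ell\rceil$ and $x_0:=0$. Iterate $x_{t+1}:=x_t-\eta(\hat\cA_tx_t-b)$. Here $\hat\cA_t$ is $\cI$ plus an average of $k$ independent terms, each equal to $\mathbf A_i\otimes\mathbf A_i$ with probability $w_i$, and to zero with the remaining probability. Then $\E\hat\cA_t=\cA$ and $\E\normf{(\hat\cA_t-\cA)x}^2\le\frac{R^2}k\norm{x}_{\cA}^2$. With $e_t:=x_t-x^\star$, we get
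\[\E\normf{e_{t+1}}^2\le\E\normf{e_t}^2-\eta\,\E\norm{e_t}_{\cA}^2+\frac\eta{20}\big(\E\norm{e_t}_{\cA}^2+\norm{x^\star}_{\cA}^2\big).\]
Sum this over $T:=\lceil20\ell\rceil$ steps. The average $\bar x$ of $x_0,\dots,x_{T-1}$ satisfies $\E\norm{\bar x-x^\star}_{\cA}^2\le\frac19\norm{x^\star}_{\cA}^2$. These steps cost $O(T(k/d+1)d^\omega)=O(R^2d^{\omega-1})$, apart from sampling the indices.

Now repeat on the residual, which can be computed in time $O((n+d)d^{\omega-1})$. Each repetition divides the expected squared error by $9$. By Markov's inequality, we can apply $(\cI+\cM_s)^{-1}$ to relative accuracy $2^{-\mathrm{polylog}}$, with high probability, in time $\tO((n+R^2)d^{\omega-1})$.

\paragraph{Step 2: a matrix function.} Let $q(x):=x^{p/2-1}(1+x^p)^{-1/2}$. Then $xq(x)^2=\psi'(x)$ and $x^2q(x)^2=\chi(x)$. In the variable $b:=1/(1+x)\in[0,1]$,
\[q=\frac{b(1-b)^{p/2-1}}{\sqrt{b^p+(1-b)^p}}.\]
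The polynomial under the square root has leading coefficient $2$. Its $p$ roots are $1/(1+\zeta)$ for $\zeta^p=-1$, and their imaginary parts have magnitude at least $\frac\pi{4p}$. So $q$ is analytic, and bounded by $p^{O(p)}$, on the region where $|b|\le2$ and $|\mathrm{Im}\,b|\le\frac1{2p}$.

By Bernstein's theorem \cite[Theorem 8.2]{Tre13}, a Chebyshev interpolant of degree $O(p^2\log p+p\log\frac1\xi)$ approximates $q$ within $\xi$ on $[0,1]$. For inverse polynomial $\xi$, its coefficients are at most $2^{\mathrm{polylog}}$. So Horner's rule, with the solver of Step 1, applies $q(\cM_s)$ to inverse polynomial accuracy using polylogarithmically many solves.

\paragraph{Step 3: quadrature.} Substitute $s=e^t$ in \eqref{eq:Y} and \eqref{eq:K}. Since $\psi'(x)=\frac1p\sum_{\zeta^p=-1}(x-\zeta)^{-1}$, the integrands become
\[\mathsf y(t)=\frac sp\sum_{\zeta^p=-1}(\cM_w-\zeta\cN_s)^{-1},\qquad\mathsf k(t)=s\cW^{-1}\cN_s^{-1}\cM_w\,\mathsf y(t)\,\cW^{-1}.\]
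Let $t$ be complex with $|\mathrm{Im}\,t|\le a:=\frac\pi{2p}$. Every point in the numerical range of $\zeta\cN_s$ has modulus at least $1$, and makes an angle of at least $a$ with the positive real axis. The numerical range of $\cM_w$ lies on that axis. So each inverse exists and has norm at most $1/\sin a\le p$. Hence $\mathsf y$ and $\mathsf k$ are analytic in this strip, and $\normop{\mathsf y(t)}\le p|s|$.

When $|s|\ge2R^2$, we have $\normop{\cN_s^{-1}\cM_w}\le R^2/|s|\le\frac12$. The formula
\[\mathsf y(t)=s(\cN_s^{-1}\cM_w)^{p-1}\big(\cI+(\cN_s^{-1}\cM_w)^p\big)^{-1}\cN_s^{-1}\]
then gives $\normop{\mathsf y(t)}\le2(R^2/|s|)^{p-1}$. Also $\normop{\mathsf k(t)}\le2dR^2\normop{\mathsf y(t)}$ throughout the strip. So both integrands decay exponentially in $|\mathrm{Re}\,t|$, and their norms have integral at most $M=\mathrm{poly}(R)$ along every horizontal line in the strip.

For such functions, the trapezoidal rule with step $h$ has error at most $2M/(e^{2\pi a/h}-1)$ \cite[Theorem 5.1]{TW14}. Take $h=\Theta(1/(p\log\frac R\xi))$, and keep only the nodes with $|t|\le O(\log\frac R\xi)$. This approximates both $\cY$ and $\cK$ within $\xi$ in operator norm, using polylogarithmically many nodes $s$.

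For each node, independently draw $\mU_s\sim\Nor(0,\cM_w)$ and $\mathbf V_s\sim\Nor(0,\cI)$. The first of these is $\sum_i\sqrt{w_i}\gamma_iz_iz_i^\top$ for independent standard Gaussians $\gamma_i$. The matrices
\[\sum_s\sqrt{hs}\,\cN_s^{-1/2}q(\cM_s)\cN_s^{-1/2}\mU_s\qquad\text{and}\qquad\sum_s\sqrt h\,s\,\cW^{-1}\cN_s^{-1/2}\cM_sq(\cM_s)\mathbf V_s\]
are Gaussian, and their covariances are exactly the two quadrature sums. Two centered Gaussians on $\Sym^d$ whose covariances are within $\xi$ can be coupled, through the square roots of their covariances, with expected squared distance at most $d^2\xi$.

Take $\xi$ to be a small enough inverse polynomial in $n$, $R$ and $1/\delta$. Then our computed samples can be coupled with exact samples from $\Nor(0,\cY)$ and $\Nor(0,\cK)$, so that with high probability they agree within $10^{-6}/R$ in Frobenius norm.

\paragraph{Step 4: estimates.} Draw $J=O(\log\frac{nd}\delta)$ samples $\my_j$ and $\mz_j$ of each kind, and return
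\[\hat\tau_i:=\frac1J\sum_j(z_i^\top\my_jz_i)^2,\qquad\hat F:=\frac1J\sum_j\Tr(\mrho\mz_j^2),\qquad\hat\mg:=\frac1J\sum_j\mz_j^2(\Gamma\id+\mz_j^2)^{-1}.\]
First suppose the samples are exact. Then $\hat\tau_i$ and $\hat F$ are averages of nonnegative Gaussian quadratic forms, with means $\tau_i$ and $\ip{\cK}{\cW}=F$. With high probability they are within a factor $1\pm0.05$ of these means. The matrix Hoeffding inequality \cite{Tro12} gives $\normop{\hat\mg-\mg}\le c_0/40$.

Passing to the computed samples changes $\sqrt{\hat\tau_i}$ and $\sqrt{\hat F}$ by at most $10^{-6}$. It changes $\hat\mg$ by at most $10^{-6}$ as well, because $\Gamma(\Gamma\id+\mz^2)^{-1}=\sqrt\Gamma\,\mathrm{Im}(\mz-\mathrm i\sqrt\Gamma\,\id)^{-1}$ is $\Gamma^{-1/2}$-Lipschitz in $\mz$. The claimed bounds follow. The total cost is that of polylogarithmically many calls to the solver of Step 1. \qed

\end{document}
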